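\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\EC}{\mathrm{EC}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[CLTs at all supercritical levels]{Central limit theorems for the unbounded excursion component of a Gaussian field at all supercritical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f=q\ast W$ be a smooth stationary Gaussian field on $\R^d$, $d\geq2$, satisfying the usual hypotheses for a sharp percolation transition at a level $\ell_c$. We show that for every $\ell<\ell_c$ the volume, surface area and Euler characteristic of the unbounded component of $\{f\geq\ell\}$ in a growing box satisfy non-degenerate central limit theorems. The kernel $q$ need only decay like $|x|^{-\beta}$ for some $\beta>d$, and the result fails for $\beta=d$. For $d\geq3$ and $\ell\geq-\ell_c$, earlier results were conditional on the decay of truncated connection probabilities. We prove that these decay exponentially throughout the supercritical regime, using a local surgery whose multiplicity is controlled by counting important cuts in a graph.
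\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Background and motivation}
The excursion sets $\{f\geq\ell\}$ of a smooth stationary Gaussian field form a percolation model in the continuum. For a wide class of fields there is a critical level $\ell_c$ below which the excursion set has a unique unbounded component $\{f\geq\ell\}_\infty$. Its basic statistics in the box $\Lambda_n=[-n,n]^d$ are
\begin{gather*}
\mu_\Vol(\Lambda_n)=\Vol[\Lambda_n\cap\{f\geq\ell\}_\infty],\qquad
\mu_\SA(\Lambda_n)=\mathcal H^{d-1}[\Lambda_n\cap\partial\{f\geq\ell\}_\infty],\\
\mu_\EC(\Lambda_n)=\EC[\Lambda_n\cap\{f\geq\ell\}_\infty],
\end{gather*}
where $\mathcal H^{d-1}$ is Hausdorff measure and $\EC$ is the Euler characteristic.

McAuley \cite{mca} proved central limit theorems (CLTs) for these functionals under two restrictions. The first is that correlations decay much faster than integrability requires. The second is that large bounded components are super-polynomially unlikely. This \emph{truncated connection decay} is known for $\ell<-\ell_c$, which settles the planar case since there $\ell_c=0$. For $d\geq3$ it leaves open the interval $[-\ell_c,\ell_c)$. For the Bargmann--Fock field this interval contains the level zero \cite{drrv}. In this paper we remove both restrictions.

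\subsection{Statement of main results}
Let $W$ be a white noise on $\R^d$, $d\geq2$, and let $f=q\ast W$, with covariance $K=q\ast q$ and $K(0)=1$. We work under the standing assumption of \cite{mca}.

\begin{assumption}\label{a:main}
\leavevmode
\begin{enumerate}
\item $K\in C^{8+\epsilon}$ for some $\epsilon>0$, $q\in C^3$, and $\partial^\alpha q\in L^2$ for $|\alpha|\leq3$.
\item For some $\beta>d$ we have $|\partial^\alpha q(x)|\leq C(1+|x|)^{-\beta}$ for $|\alpha|\leq2$.
\item $q$ is invariant under permutations and sign changes of the coordinates.
\item $K\geq0$ if $d=2$, and $q\geq0$ if $d\geq3$.
\end{enumerate}
\end{assumption}

Examples are the Bargmann--Fock field, sufficiently smooth Mat\'ern fields, and $q\propto(1+|x|^2)^{-\beta/2}$. We use the following description of the phase transition.

\begin{theorem}[\cite{mv,riv} for $d=2$; \cite{sev1,sev2} for $d\geq3$]\label{t:phase}
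Under Assumption~\ref{a:main} there is $\ell_c\in\R$ such that, almost surely, $\{f\geq\ell\}$ has no unbounded component if $\ell>\ell_c$ and exactly one if $\ell<\ell_c$. If $d\geq3$ and $\ell<\ell_c$, then for some $b>0$ the set $\{f\geq\ell\}\cap(\R^2\times[0,b]^{d-2})$ has an unbounded component with positive probability.
\end{theorem}

Our main result needs no further hypothesis.

\begin{theorem}\label{t:clt}
Let $f$ satisfy Assumption~\ref{a:main}, let $\ell<\ell_c$ and let $\star\in\{\Vol,\SA,\EC\}$. There is $\sigma=\sigma_\star(\ell)\in(0,\infty)$ such that, as $n\to\infty$ along the integers,
\[
\frac{\Var[\mu_\star(\Lambda_n)]}{(2n)^d}\to\sigma^2\qquad\text{and}\qquad
\frac{\mu_\star(\Lambda_n)-\E[\mu_\star(\Lambda_n)]}{(2n)^{d/2}}\xrightarrow{d}\mathcal N(0,\sigma^2).
\]
\end{theorem}

The main step is the following result, conjectured in \cite[Section~1.4]{mca}.

\begin{theorem}\label{t:decay}
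Let $f$ satisfy Assumption~\ref{a:main} and let $\ell<\ell_c$. There are $C,c>0$ such that for all $n\geq2$
\[
\P\big(\text{a bounded component of $\{f\geq\ell\}$ meets both $\Lambda_1$ and $\partial\Lambda_n$}\big)\leq Ce^{-cn}.
\]
\end{theorem}

The range $\beta>d$ in Theorem~\ref{t:clt} cannot be enlarged.

\begin{proposition}\label{p:sharp}
Let $q\propto(1+|x|^2)^{-d/2}$, and let $\ell$ be a level at which $\{f\geq\ell\}$ has an unbounded component (any $\ell<0$ will do \cite{mrv}). Then $n^{-d}\Var[\mu_\Vol(\Lambda_n)]\to\infty$.
\end{proposition}

\subsection{Outline of the proof}
\leavevmode

\underline{Truncated connection decay:} In Bernoulli percolation one explores a cluster and gives it a new chance to join the infinite cluster in every slab that it enters \cite{ccn,gm}. Our field may be analytic, so we avoid exploration. We write $f$ as a supercritical field $f_0$ plus rare independent bumps, and fix a family $G$ of long paths in $\{f_0>\ell\}$. A long path in a box of size $L$ passes polynomially many sites at which switching on a few bumps would attach it to $G$.

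Given a large component which avoids $G$, we switch on the bumps at $j$ of these sites. The difficulty is to recover the sites from the outcome, because the bumps also attach other components, which may be large. However, in a graph encoding the new excursion set, the old component can be cut off from $G$ by deleting $o(\log L)$ edges. The theorem on important cuts then leaves only $L^{d+o(1)}$ possibilities for the sites, whatever the fixed value of $j$. Hence large components meet $G$. Sprinkling and renormalisation complete the proof.

\underline{Central limit theorem:} Each functional is an integral of $\ind\{x\in\{f\geq\ell\}_\infty\}$ against a singular weight depending on $\nabla f(x)$ and $\nabla^2f(x)$. Near two points at distance $R$ we split off independent random quadratic polynomials from the field. Averaging over them makes the integrands Lipschitz, at a cost of only a small power of $R$. The covariances therefore decay almost as fast as $K$, and we can approximate by finitely dependent fields.

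\underline{Positivity of variance:} If $\sigma=0$, then a localised shift of the field cannot change the expected value of the functional. We construct shifts which do.

\subsection{Discussion}
\leavevmode

\underline{Related work:} The CLTs of \cite{mca} require $\beta>3d$ for the volume, and larger exponents for the other two functionals (more than $9d$ for the surface area). The variance is shown there to be positive when $q\geq0$ and $\ell<-\ell_c$, with $d=2$ for the Euler characteristic. McAuley \cite{mcb} later proved a non-degenerate, quantitative CLT for the volume with $\beta>d$. Cheng, Liu, Shao and Xu \cite{clsx} obtained Berry--Esseen bounds and positive variance for all three functionals in all dimensions, keeping the restrictions of \cite{mca} on $\beta$ and assuming $q\geq0$ for $\SA$ and $\EC$.

All of these results assume truncated connection decay. By Theorem~\ref{t:decay} that assumption can be deleted for fields satisfying Assumption~\ref{a:main}. In particular, the rate $n^{-d/2}$ of \cite{clsx} for the Bargmann--Fock field holds at every supercritical level. We do not prove a rate ourselves. On the way to Theorem~\ref{t:decay} we also establish local uniqueness (Proposition~\ref{p:unique}), which was left open in \cite{sev1}.

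\underline{Sources of the method:} Shifts of the field replace the finite energy property in \cite{sev1,sev2}. Important cuts were introduced by Marx \cite{marx}, and our use of them is a variant of the `anti-isolation' argument from parameterised complexity (see \cite{pw}). They were recently applied to Bernoulli percolation in \cite{dlrsv}. Section~\ref{ss:glue} follows the sprinkling argument of Benjamini and Tassion \cite{bt}, adapted to the Gaussian free field in \cite{dgrs}. Covariance inequalities for Lipschitz functionals are the basis of quasi-association \cite{bs,mcb}. Mean shifts are used to bound the variance from below in \cite{mca,clsx}.

\section{Gaussian estimates and topological stability}
Assumption~\ref{a:main} is in force from now on, except in the proof of Proposition~\ref{p:sharp}. We write $B_v=v+[0,1]^d$ for $v\in\Z^d$. A \emph{unit face} is a closed face of some $B_v$, of any dimension from $0$ to $d$. The standard Gaussian density and distribution function are $\phi$ and $\Phi$. The constants $C,c>0$ may change from line to line.

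\subsection{Gaussian estimates}
The field is almost surely $C^4$, and $|\partial^\alpha K(x)|\leq C(1+|x|)^{-\beta}$ for $|\alpha|\leq4$. Since $\hat q(0)^2=\int K>0$, we may fix $\omega\in(0,1/d)$ such that $|\hat q|\geq c$ on $[-\omega,\omega]^d$. In particular, any finite family of distinct derivatives of $f$, at one or several points, is non-degenerate. Also $\nabla f(x)$ is independent of $\nabla^2f(x)$. Almost surely $f$ is Morse on every unit face and has no critical point there at a given level \cite[Chapter~11]{at}.

Let $\cS$ be the space of real Schwartz functions with Fourier transform supported in $[-\omega,\omega]^d$. Each $h\in\cS$ equals $q\ast k_h$, where $\hat k_h=\hat h/\hat q$ and $\|k_h\|_2\leq C\|h\|_2$. The Cameron--Martin formula reads
\begin{equation}\label{e:cm}
\E[F(f+h)]=\E\big[F(f)\exp\big(W(k_h)-\tfrac12\|k_h\|_2^2\big)\big].
\end{equation}
If a functional $F$ of $W$ changes by at most $\lambda\|k\|_2$ when any $k\in L^2$ is added to $W$, then Gaussian concentration \cite[Section~4.5]{bog} gives
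\begin{equation}\label{e:conc}
\P(|F-\E F|\geq t)\leq2\exp(-t^2/(2\lambda^2)).
\end{equation}
To compute $\lambda$ we use the following consequence of the Cauchy--Schwarz inequality:
\begin{equation}\label{e:young}
\sum_{v\in\Z^d}\|q\ast k\|_{C^2(B_v)}^2\leq C\sum_{v\in\Z^d}\int(1+|v-y|)^{-\beta}k(y)^2\,dy\leq C\|k\|_2^2.
\end{equation}

Fix a smooth $\zeta:\R^d\to[0,1]$ which equals one on $\Lambda_1$ and vanishes outside $\Lambda_2$, and put $f_L=(q\,\zeta(\cdot/L))\ast W$.

\begin{lemma}\label{l:trunc}
For large $L$ we have $\E\|f-f_L\|_{C^2(\Lambda_{3L})}\leq CL^{d/2-\beta}\sqrt{\log L}$. Moreover, for any finite set $S$ of points at mutual distance at least $L/5$,
\[
\P\big(\|f-f_L\|_{C^2(z+\Lambda_{3L})}\geq\tfrac13L^{-d/2}\text{ for all }z\in S\big)\leq\exp(-cL^{2\beta-2d}|S|).
\]
\end{lemma}
\begin{proof}
The kernel $\tilde q$ of $f-f_L$ satisfies $|\partial^\alpha\tilde q(x)|\leq C(L+|x|)^{-\beta}$ for $|\alpha|\leq2$. So $\partial^\alpha(f-f_L)$ has variance at most $CL^{d-2\beta}$, and its increments have standard deviation at most $C|x-y|$. Dudley's entropy bound gives the first claim. As in \eqref{e:young},
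\[
\sum_{z\in S}\|\tilde q\ast k\|^2_{C^2(z+\Lambda_{3L})}\leq CL^{d-\beta}\sum_{z\in S}\int(L+|z-y|)^{-\beta}k(y)^2\,dy\leq CL^{d-2\beta}\|k\|_2^2.
\]
Now apply \eqref{e:conc} to $\sum_{z\in S}\|f-f_L\|_{C^2(z+\Lambda_{3L})}$, whose mean is $o(L^{-d/2}|S|)$.
\end{proof}

\begin{lemma}\label{l:lip}
Let $U_1,U_2$ be continuous, centred, jointly Gaussian processes on compact metric spaces, with $|\Cov[U_1(x),U_2(y)]|\leq\bar K$ for all $x,y$. Suppose that for $i=1,2$
\[
|F_i(u)-F_i(u')|\leq\lambda_i(1+\|u\|_\infty+\|u'\|_\infty)^N\|u-u'\|_\infty.
\]
Then $|\Cov[F_1(U_1),F_2(U_2)]|\leq\bar K\prod_{i=1}^2\lambda_i\big\|(1+2\|U_i\|_\infty)^N\big\|_{L^2}$.
\end{lemma}
\begin{proof}
For finite index sets and smooth $F_i$, Gaussian interpolation expresses the covariance as
\[
\int_0^1\sum_{x,y}\Cov[U_1(x),U_2(y)]\,\E\big[\partial_xF_1(U_1)\,\partial_yF_2\big(tU_2+\sqrt{1-t^2}\,U_2'\big)\big]\,dt,
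\]
where $U_2'$ is an independent copy of $U_2$. The claim follows because $\sum_x|\partial_xF_i(u)|\leq\lambda_i(1+2\|u\|_\infty)^N$. In general, mollify $F_i$ and interpolate $U_i$ from a finite net by a partition of unity.
\end{proof}

\subsection{Topological stability}
Let $\nabla_F$ denote the gradient along a unit face $F$, which is zero if $F$ is a vertex. For a $C^2$ function $u$ and a level $\ell$ define
\[
\tau_v(u)=\min_{F\subseteq B_v}\min_{x\in F}\big(|u(x)-\ell|+|\nabla_Fu(x)|\big),\qquad
Y_v(u)=\frac{1+\|u\|_{C^2(B_v)}}{\min\{1,\tau_v(u)\}}.
\]

\begin{lemma}\label{l:stable}
There are $C,c_0>0$, depending only on $d$, with the following properties.
\begin{enumerate}
\item The set $\{u\geq\ell\}\cap B_v$ has at most $CY_v(u)^d$ components.
\item Let $D$ be a finite union of unit cubes. Suppose that $u\leq u'$ on $D$ and $\|u'-u\|_{C^2(B_v)}\leq c_0/Y_v(u)$ for all $B_v\subseteq D$. Then $Y_v(u')\leq4Y_v(u)$ for these $v$, and each component of $\{u'\geq\ell\}\cap D$ contains exactly one component of $\{u\geq\ell\}\cap D$.
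\end{enumerate}
\end{lemma}
\begin{proof}
(1) The maximum of $u$ over a component is attained at a critical point $x$ of some face, so $u(x)\geq\ell+\tau_v(u)$. Hence the component contains all points of $B_v$ within distance $c/Y_v(u)$ of $x$.

(2) Put $u_t=u+t(u'-u)$. For small $c_0$ we have $\tau_v(u_t)\geq\tau_v(u)/2$ for all $t\in[0,1]$, which gives the bound on $Y_v(u')$. No $u_t$ has a critical point at level $\ell$ on a unit face in $D$. By the isotopy lemma \cite[Lemma~3.1]{mca} there is a continuous family of homeomorphisms $I_t$ of $D$ with $I_0=\mathrm{id}$ and $I_t(\{u\geq\ell\})=\{u_t\geq\ell\}$. If $u(x)\geq\ell$, then $t\mapsto I_t^{-1}(x)$ is a path in $\{u\geq\ell\}\cap D$ starting at $x$. So each component of $\{u\geq\ell\}\cap D$ is contained in its image under $I_1$.
\end{proof}

We will also need two results on separation. For a vertex set $Q$ in a graph, $\partial Q$ denotes the set of edges with exactly one endpoint in $Q$.

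\begin{theorem}[Important cuts; \cite{marx,cll}, see {\cite[Theorem~8.11]{cfk}}]\label{t:cuts}
Let $o\neq\mathsf t$ be vertices of a finite graph. Among the connected vertex sets $Q$ with $o\in Q$, $\mathsf t\notin Q$ and $|\partial Q|\leq\nu$, at most $4^\nu$ are maximal under inclusion.
\end{theorem}
(The boundary of such a maximal set is an important $(o,\mathsf t)$-cut in the terminology of \cite{cfk}.)

\begin{theorem}[Phragm\'en--Brouwer property; {\cite[Chapter~II]{wil}}]\label{t:pb}
If a closed subset of a cube separates two points in that cube, then so does one of its components.
\end{theorem}

\section{Truncated connection decay}
For $d=2$, Theorem~\ref{t:decay} is contained in \cite[Proposition~3.4]{mca}. So in this section $d\geq3$. Distances and diameters are taken in the supremum norm. A \emph{site} is a point of $\Z^d$, and a \emph{chain} is a sequence of sites in which consecutive terms are at distance one. The sites whose cubes meet a given connected set are connected by chains.

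Most of the section is devoted to the following statement.

\begin{proposition}[Local uniqueness]\label{p:unique}
Fix $\ell_*<\ell_c$ and $\gamma\in(0,1)$. With probability tending to one as $L\to\infty$, uniformly in $\ell\in[\ell_*-1,\ell_*]$, any two paths in $\{f\geq\ell\}\cap\Lambda_L$ of diameter at least $L^\gamma$ are connected in $\{f\geq\ell\}\cap\Lambda_{3L}$.
\end{proposition}

The integer $L$ is assumed large, and all estimates below are uniform in $\ell\in[\ell_*-1,\ell_*]$.

\subsection{A decomposition of the field}
Fix $\psi\in\cS$ such that $\psi\geq0$, $\psi>0$ on $\Lambda_1$, $|\hat\psi|\leq|\hat q|$ and
\begin{equation}\label{e:psi}
|\partial^\alpha\psi(x)|\leq Ce^{-\sqrt{|x|}}\qquad\text{for }|\alpha|\leq2.
\end{equation}
For instance, take a small multiple of $\varphi^2$, where $\hat\varphi$ is an even non-negative bump function of Gevrey class $3/2$ supported in $[-\omega/2,\omega/2]^d$.

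Put $\psi_v=\psi(\cdot-v)$ and let $(Z_v)_{v\in\Z^d}$ be independent standard Gaussians. By Poisson summation, $\sum_v\psi_v$ is the constant $\int\psi$, and $\sum_vZ_v\psi_v$ is stationary with spectral density $|\hat\psi|^2\leq\hat q^2$. We may therefore assume that
\[
f=g+\sum_vZ_v\psi_v,
\]
where $g$ is a stationary Gaussian field independent of $Z$. Write $Y_v=Y_v(f)+|Z_v|$. The next lemma is a many-point version of \cite[Lemma~7]{ns}.

\begin{lemma}\label{l:product}
There is $a\in(0,1)$ such that, for all large $y$ and all finite $S\subset\Z^d$,
\[
\P(Y_v\geq y\text{ for all }v\in S)\leq y^{-a|S|}.
\]
\end{lemma}
\begin{proof}
By the decay of $K$ there is $R_0$ such that, for any points $x_i$ at mutual distance at least $R_0-1$, the covariance matrix of $(f(x_i),\nabla f(x_i))_i$ is bounded below by $c$ times the identity. After decreasing $a$, we may assume that $S$ lies in one residue class modulo $R_0$.

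Put $y_1=y^{1/(2d+4)}$ and $t=2y_1/y$. If $Y_v\geq y$ then one of the following holds:
\[
|Z_v|\geq y_1/3;\qquad\|f\|_{C^2(B_v)}\geq y_1/3;\qquad\|f\|_{C^2(B_v)}\leq y_1\ \text{ and }\ \tau_v(f)\leq t.
\]
One alternative holds on at least a third of $S$, and $S$ has $2^{|S|}$ subsets. So it suffices to bound by $(Cy^{-1/2})^m$ the probability that a given alternative holds at $m$ given sites. For the first this is clear. For the second, apply \eqref{e:conc} and \eqref{e:young} to the sum of the $m$ norms, which gives $e^{-cy_1^2m}$.

Under the third alternative, some face $F\subseteq B_v$, of dimension $e$ say, has a point $x$ in a fixed $t$-net of size $Ct^{-e}$ with $|f(x)-\ell|+|\nabla_Ff(x)|\leq Cy_1t$. The joint density of these variables over the $m$ sites is at most $C^m$. A union bound gives
\[
\big(C\max_et^{-e}(y_1t)^{e+1}\big)^m\leq(Cy^{-1/2})^m.\qedhere
\]
\end{proof}

Fix an integer $A\geq(2d+1)/a$. For a large integer $t$, call a site $z$ \emph{$t$-crowded} if $z+\Lambda_{t^2}$ contains at least $\sqrt t$ sites $v$ with $Y_v>t^A$.

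\begin{lemma}\label{l:crowd}
\leavevmode
\begin{enumerate}
\item If the cubes $z_i+\Lambda_{t^2}$, $i\leq m$, are disjoint, then all the $z_i$ are $t$-crowded with probability at most $e^{-m\sqrt t}$.
\item If $z$ is not $t$-crowded, then any chain from $z$ which reaches distance $t^2/2$ contains a site $x\in z+\Lambda_{t^2/2}$ such that $Y_v\leq t^A$ for all $v\in x+\Lambda_{4t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:product}, the probability in (1) is at most $((3t^2)^dt^{-aA})^{m\lceil\sqrt t\rceil}$. In (2), the chain has a site at each integer distance from $z$ up to $t^2/2$. Each of the fewer than $\sqrt t$ exceptional sites rules out at most $8t+1$ of these distances.
\end{proof}

We now introduce the bumps. Put
\[
s=\lceil\log^{10}L\rceil,\qquad\rho=\lceil(\log\log L)^3\rceil,\qquad M=\rho^{A+1}.
\]
Let $U_v$ be Bernoulli variables with parameter $e^{-3M^2}$, independent of each other and of $(g,Z)$. Define
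\[
\eta_v=U_v\ind\{M/2\leq Z_v<3M/2\},\qquad Z_v^0=Z_v-M\eta_v,\qquad f_0=g+\sum_vZ_v^0\psi_v.
\]
Then $f=f_0+M\sum_v\eta_v\psi_v\geq f_0$. Given $\mathcal F_0=\sigma(g,Z^0)$, the variables $\eta_v$ are independent. If $|Z_v^0|<M/2$, the conditional odds of $\eta_v=1$ are $e^{-3M^2}\phi(Z_v^0+M)/\phi(Z_v^0)\geq e^{-4M^2}$.

Let $I_x=\Z^d\cap(x+\Lambda_{2\rho})$ and $h_x=M\sum_{v\in I_x}\psi_v$. On the event that $|Z_v^0|<M/2$ for all $v\in I_x$,
\begin{equation}\label{e:kappa}
\P(\eta\equiv1\text{ on }I_x\mid\mathcal F_0)\geq\kappa:=\big(\tfrac12e^{-4M^2}\big)^{|I_x|}=L^{-o(1)}.
\end{equation}

\subsection{Good sites}
Call a site $x$ \emph{good} if
\begin{itemize}
\item[(G1)] $x+\Lambda_\rho$ meets an unbounded component of $\{f_0>\ell\}$;
\item[(G2)] $Y_v\leq\rho^A$ for all $v\in x+\Lambda_{4\rho}$;
\item[(G3)] $Y_v\leq s^A$ for all $v\in x+\Lambda_s$.
\end{itemize}
The \emph{core} of $x$ is the cube $x+\Lambda_{\rho+2}$. Call $x$ \emph{usable} if (G1) holds, $|Z^0_v|<M/2$ on $I_x$, and $f_0+h_x\geq\ell$ on the core. Usability is $\mathcal F_0$-measurable.

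Good sites are usable. Indeed, (G2) forces $\eta\equiv0$ on $x+\Lambda_{4\rho}$. By \eqref{e:psi} we then have $f_0\geq f-1\geq-\rho^A-1$ on the core, while $h_x\geq cM$ there.

\begin{lemma}\label{l:dense}
If the sites $x_1,\dots,x_m$ have $i$-th coordinates at least $3\rho$ apart for some $i$, then (G1) fails at all of them with probability at most $e^{-cm\rho}$.
\end{lemma}
\begin{proof}
Fix $\delta>0$ with $\ell_*+3\delta<\ell_c$, and put $\delta'=\delta/\int\psi$. For large $M$ and all $t$,
\[
\P(Z_v^0\leq t)\leq\Phi(t)+e^{-3M^2}\ind\{|t|\leq3M/2\}\leq\Phi(t+\delta').
\]
Hence $f_0$ stochastically dominates $f-\delta$. It is thus enough to bound the probability that no $x_l+\Lambda_\rho$ meets $\{f\geq\ell_*+2\delta\}_\infty$.

By Theorem~\ref{t:phase} and symmetry there are $b_0,\theta>0$ such that, with probability at least $\theta$, the cube $[0,b_0]^d$ meets an unbounded component of $\{f\geq\ell_*+3\delta\}\cap\{y:0\leq y_i\leq b_0\}$. The cubes $x_l+\Lambda_\rho$ together contain $N\geq cm\rho$ translates of $[0,b_0]^d$ whose corresponding slabs are at mutual distance at least two. Let $T_r$ be the supremum of the levels at which the $r$-th translate is connected to infinity inside its slab, and put
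\[
F=\sum_{r=1}^N\min\{\delta,(T_r-\ell_*-2\delta)_+\}.
\]
Then $\E F\geq\theta\delta N$. Adding a function to $f$ changes $T_r$ by at most the supremum of its modulus over the $r$-th slab. So by \eqref{e:young} we may apply \eqref{e:conc} with $\lambda=C\sqrt N$, and $\P(F=0)\leq2e^{-cN}$. If $F>0$, one of the cubes meets $\{f\geq\ell_*+2\delta\}_\infty$.
\end{proof}

Put $b=(d+1)/a$. Let $\mathcal E$ be the event that $Y_v\leq L^b$ for all $v\in\Lambda_{3L}$, and that every chain in $\Lambda_{3L}$ of diameter at least $2s^2$ contains a good site. On $\mathcal E$, a chain in $\Lambda_{3L}$ of diameter $r$ contains at least $\lfloor r/(5s^2)\rfloor$ good sites at mutual distance at least $s^2$.

\begin{lemma}\label{l:good}
$\P(\mathcal E)\to1$ as $L\to\infty$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{l:product} and~\ref{l:crowd}, with probability tending to one we have $Y_v\leq L^b$ on $\Lambda_{3L}$ and no site of $\Lambda_{3L}$ is $s$-crowded. Assume this, and suppose that a chain of diameter at least $2s^2$ has no good site.

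By Lemma~\ref{l:crowd}(2) it has a subchain in some cube $x'+\Lambda_s$, running from $x'$ to the boundary, all of whose sites satisfy (G3). The endpoints of the subchain differ by $s$ in some coordinate $i$. Put $m=\lfloor s/(8\rho^2)\rfloor$, and choose sites $z_1,\dots,z_{2m}$ on the subchain whose $i$-th coordinates are spaced $3\rho^2$ apart. If $z_l$ is not $\rho$-crowded, then some site $x_l$ of the subchain within distance $\rho^2/2$ of $z_l$ satisfies (G2). This site must violate (G1).

So either $m$ of the $z_l$ are $\rho$-crowded, or $m$ of the $x_l$ violate (G1). Sum over $x'$, $i$ and the positions of these $m$ sites. By Lemmas~\ref{l:crowd} and~\ref{l:dense} the total probability is at most
\[
CL^d(3s)^{dm}\big(e^{-m\sqrt\rho}+e^{-cm\rho}\big).
\]
This tends to zero because $\sqrt\rho/\log s\to\infty$ and $m/\log L\to\infty$.
\end{proof}

For each unit cube in $\Lambda_{3L}$ which meets an unbounded component of $\{f_0>\ell\}$, choose a path in $\{f_0>\ell\}\cap\Lambda_{3L}$ from that cube to $\partial\Lambda_{3L}$, in an $\mathcal F_0$-measurable way. Let $G$ be the union of these paths, of which there are at most $(6L)^d$. If $x$ satisfies (G1) and $x+\Lambda_\rho\subseteq\Lambda_{3L}$, then $x+\Lambda_\rho$ meets $G$.

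\subsection{Large components meet $G$}
\begin{lemma}\label{l:surgery}
With probability tending to one, every path in $\{f\geq\ell\}\cap\Lambda_L$ of diameter at least $L^\gamma$ is connected to $G$ in $\{f\geq\ell\}\cap\Lambda_{2L}$.
\end{lemma}
\begin{proof}
Fix $j=\lceil2(d+1)/\gamma\rceil$. Below, $J$ ranges over the sets of $j$ sites in $\Lambda_{L+1}$ at mutual distance at least $s^2$. Let $E_J$ be the event that
\begin{itemize}
\item $Y_v\leq L^b$ on $\Lambda_{3L}$, and all sites of $J$ are good;
\item some component $\mathcal C$ of $\{f\geq\ell\}\cap\Lambda_{2L}$ avoids $G$ and meets $B_x$ for every $x\in J$.
\end{itemize}
If $\mathcal E$ holds and the conclusion of the lemma fails, then the offending path meets the cubes of at least $L^{\gamma/2}$ well-separated good sites. So at least $cL^{\gamma j/2}\geq cL^{d+1}$ of the events $E_J$ occur. By Lemma~\ref{l:good} it suffices to prove that
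\begin{equation}\label{e:sumJ}
\sum_J\P(E_J)\leq L^{d+o(1)}.
\end{equation}

Condition on $\mathcal F_0$, so that $G$ is fixed and $E_J$ is a set of configurations $\eta$. On $E_J$ we have $\eta\equiv0$ on $\bigcup_{x\in J}I_x$. Let $E_J'$ be the image of $E_J$ under the map which changes these values to one. By \eqref{e:kappa}, $\P(E_J\mid\mathcal F_0)\leq\kappa^{-j}\P(E_J'\mid\mathcal F_0)$. Hence \eqref{e:sumJ} will follow if almost every configuration $\eta'$ belongs to at most $L^{d+o(1)}$ of the sets $E_J'$.

\emph{Step 1: a graph.} Fix $\eta'$, and let $f'=f_0+M\sum_v\eta_v'\psi_v$. A \emph{piece} is a pair consisting of a cube $B_v\subseteq\Lambda_{2L}$ and a component of $\{f'\geq\ell\}\cap B_v$. There are almost surely finitely many pieces. Join two pieces by an edge if they intersect. Call a piece \emph{terminal} if it is the whole of its cube and meets $G$. Add a further vertex $\mathsf t$, joined to every terminal piece. This graph does not depend on $J$.

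\emph{Step 2: stability away from $J$.} Suppose that $\eta'\in E_J'$. Its preimage has field $f=f'-h_J$, where $h_J=\sum_{x\in J}h_x$. Let $\mathcal C$ be the component provided by $E_J$. Call a cube, and each of its pieces, \emph{inner} if the cube lies in $x+\Lambda_{3\rho}$ for some $x\in J$, and \emph{outer} otherwise.

Let $B_v\subseteq\Lambda_{2L}$ be outer or adjacent to an outer cube. Then $B_v$ is at distance at least $\rho/2$ from each $I_x$, $x\in J$. There are two cases.
\begin{itemize}
\item If $v\in x+\Lambda_s$ for some $x\in J$, then $Y_v\leq s^A$ by (G3). By \eqref{e:psi}, $\|h_J\|_{C^2(B_v)}\leq CjM\rho^de^{-\sqrt{\rho/2}}\leq s^{-A-1}$.
\item Otherwise $Y_v\leq L^b$ and $\|h_J\|_{C^2(B_v)}\leq CjM\rho^de^{-\sqrt{s/2}}\leq L^{-b-1}$.
\end{itemize}
So Lemma~\ref{l:stable}(2) applies to $f\leq f'$ on any union of such cubes. Applying it to one cube and to two adjacent cubes, we obtain the following.
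\begin{itemize}
\item[(a)] If an outer piece $P$ meets $\mathcal C$, then $P\cap\{f\geq\ell\}\subseteq\mathcal C$. In particular $P$ is not terminal, since $G\subseteq\{f\geq\ell\}$ and $G\cap\mathcal C=\emptyset$.
\item[(b)] If two outer pieces intersect and one of them meets $\mathcal C$, then so does the other.
\item[(c)] At most $Cj\rho^{d+2dA}$ edges join an inner piece to an outer piece. This is because $Y_v(f')\leq4\rho^A$ on the cubes concerned, by (G2), so that each has at most $C\rho^{dA}$ pieces.
\end{itemize}

\emph{Step 3: a small cut.} Consider the subgraph induced by all inner pieces together with the outer pieces that meet $\mathcal C$. Since $\mathcal C$ is connected, the pieces which meet $\mathcal C$ lie in a single component $Q$ of this subgraph. By (a) and (b), each edge of $\partial Q$ joins an inner piece either to an outer piece or to $\mathsf t$. A cube has at most one terminal piece, so (c) gives
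\[
|\partial Q|\leq\nu:=\lceil Cj\rho^{d+2dA}\rceil=o(\log L).
\]
Each $x\in J$ is usable, so $f'\geq\ell$ on its core. The core meets both $\mathcal C$ and $G$. Hence $Q$ contains a terminal piece in the core of each $x\in J$.

\emph{Step 4: counting.} Choose a terminal piece $o\in Q$; there are at most $(4L)^d$ possibilities. Given $o$, the set $Q$ is contained in one of the at most $4^\nu$ maximal sets of Theorem~\ref{t:cuts}. Such a set contains at most $\nu$ terminal pieces, because each contributes a boundary edge to $\mathsf t$. Every $x\in J$ is within distance $\rho+2$ of one of them. The number of possible $J$ is therefore at most
\[
(4L)^d\,4^\nu\big(\nu(3\rho)^d\big)^j=L^{d+o(1)}.\qedhere
\]
\end{proof}

\subsection{Connecting the paths of $G$}\label{ss:glue}
Together with Lemma~\ref{l:surgery}, the next lemma proves Proposition~\ref{p:unique}.

\begin{lemma}
With probability tending to one, $G\cap\Lambda_{2L}$ lies in a single component of $\{f\geq\ell\}\cap\Lambda_{3L}$.
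\end{lemma}
\begin{proof}
Condition on $\mathcal F_0$. By Lemma~\ref{l:good} we may assume that every chain in $\Lambda_{3L}$ of diameter at least $2s^2$ contains a usable site. Call a usable site $x$ \emph{open} if $\eta\equiv1$ on $I_x$. In that case $f\geq\ell$ on its core.

Let $V_i=\Lambda_{3L-i\lfloor\sqrt L\rfloor}$ for $0\leq i\leq i_*:=\lceil\log^2L\rceil$. Link two paths of $G$ at stage $i$ if they intersect, or if both meet the core of an open site $x$ with $I_x\subseteq V_0\setminus V_i$. This generates an equivalence relation, and equivalent paths are connected in $\{f\geq\ell\}\cap\Lambda_{3L}$. Let $N_i$ be the number of stage-$i$ classes that meet $V_i$. We claim that
\begin{equation}\label{e:halve}
\P\big(N_{i+1}>\max\{1,N_i/2\}\big)\leq(6L)^d(1-\kappa)^{L^{1/3}}.
\end{equation}
Since $N_0\leq(6L)^d$ and $V_{i_*}\supseteq\Lambda_{2L}$, this implies the lemma.

Condition also on $\eta$ in $V_0\setminus V_i$. We may assume that at least two stage-$i$ classes meet $V_{i+1}$, as otherwise $N_{i+1}\leq1$. Let $\mathcal K$ be the union of the paths in one of them, and let $\mathcal K'$ be the union of all other paths of $G$. These are disjoint compact sets, and each contains a path from $V_{i+1}$ to $\partial V_0$. The set
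\[
\{z\in V_0:\dist(z,\mathcal K)=\dist(z,\mathcal K')\}
\]
separates these two paths in $V_0$. By Theorem~\ref{t:pb}, so does one of its components $F$. If $V_{i+1}\subseteq\Lambda_t\subseteq V_0$, then $\partial\Lambda_t$ is connected and meets both paths, so it meets $F$.

It follows that $F$ meets the cubes of at least $L^{1/3}$ usable sites $x$ whose sets $I_x$ are disjoint and lie in $V_i\setminus V_{i+1}$. A point of $F\cap B_x$ is within distance $\rho+1$ of $G$, and hence of both $\mathcal K$ and $\mathcal K'$. So the core of $x$ meets both sets. By \eqref{e:kappa}, one of these sites is open except with probability $(1-\kappa)^{L^{1/3}}$. If so, $\mathcal K$ merges at stage $i+1$ with another stage-$i$ class that meets $V_i$. If this happens for every choice of $\mathcal K$, then $N_{i+1}\leq N_i/2$. This proves \eqref{e:halve}.
\end{proof}

\subsection{Renormalisation}
\begin{proof}[Proof of Theorem~\ref{t:decay}]
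Fix $\ell_*\in(\ell,\ell_c)$ with $\ell_*<\ell+1$. Let $L=5N$ and $\epsilon=L^{-d/2}$. The \emph{cells} are the cubes $z+\Lambda_N$ with $z\in2N\Z^d$. For a function $u$, a \emph{long path at $z$} is a path in $\{u\geq\ell\}\cap(z+\Lambda_{4N})$ of diameter at least $N$. Call the cell at $z$ \emph{sound for $u$} if
\begin{itemize}
\item each of the $3^d$ cells in $z+\Lambda_{3N}$ meets a long path at $z$;
\item any two long paths at $z$ are connected in $\{u\geq\ell\}\cap(z+\Lambda_{3L})$.
\end{itemize}

\emph{Step 1: with probability tending to one, the cell at $0$ is sound for every $u$ with $\|u-f\|_{C^2(\Lambda_{3L})}\leq\epsilon$.} Such a $u$ satisfies $u\geq f-\epsilon$. The first condition therefore holds if each of the $3^d$ cells meets $\{f\geq\ell_*\}_\infty$, which has probability tending to one.

For the second condition, define $Y_v$ at level $\ell+\epsilon$ and put $t=\lceil L^{1/A}\rceil$. With probability tending to one, no site of $\Lambda_L$ is $t$-crowded, and the conclusion of Proposition~\ref{p:unique} holds at level $\ell+\epsilon$ with $\gamma=1/(2A)$. By Lemma~\ref{l:crowd}(2), a long path for $u$ meets some $B_x$ such that $Y_v\leq t^A=o(1/\epsilon)$ throughout $D=x+\Lambda_t$. It then has a subpath in $D$ from $B_x$ to $\partial D$.

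Apply Lemma~\ref{l:stable}(2) to $f-\epsilon\leq u$, both on $D$ and on each unit cube in $D$. The component of $\{u\geq\ell\}\cap D$ containing the subpath contains a component of $\{f\geq\ell+\epsilon\}\cap D$ which meets every unit cube of $D$ visited by the subpath. The latter component has diameter at least $t-3>L^\gamma$. Any two such components are connected in $\{f\geq\ell+\epsilon\}\cap\Lambda_{3L}\subseteq\{u\geq\ell\}$. This proves the claim.

\emph{Step 2: decoupling.} Let $\mathcal U_z\subseteq C^2(z+\Lambda_{3L})$ be the set of functions for which the cell at $z$ is not sound. If $f\in\mathcal U_z$ then
\[
\dist_{C^2}(f_L,\mathcal U_z)\leq\epsilon/2\qquad\text{or}\qquad\|f-f_L\|_{C^2(z+\Lambda_{3L})}\geq\epsilon/3.
\]
The probability of the first event tends to zero, by Step 1 and Lemma~\ref{l:trunc}. These events have a range of dependence which is bounded in units of cells. Events of the second type are controlled by Lemma~\ref{l:trunc}, as $\beta>d$. Hence any $m$ given cells are all unsound for $f$ with probability at most $p_L^m$, where $p_L\to0$ as $L\to\infty$.

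\emph{Step 3: a Peierls argument.} Let $\mathcal C$ be a bounded component which meets $\Lambda_1$ and $\partial\Lambda_n$, where $n\geq10L$. Let $\Gamma$ be the union of the cells that meet $\mathcal C$. If such a cell is sound, then $\mathcal C$ contains a long path at its centre, and so $\mathcal C$ meets all neighbouring cells. Thus every cell of $\Gamma$ that meets $\partial\Gamma$ is unsound.

By Theorem~\ref{t:pb}, some component of $\partial\Gamma$ separates $\mathcal C$ from infinity. This yields a connected union of $m\geq cn/L$ unsound cells, one of which is within distance $CmL$ of the origin. There are at most $C^m$ such unions of $m$ cells. Fix $L$ so large that $Cp_L\leq1/2$, and sum over $m$.
\end{proof}

\section{Volume, surface area and Euler characteristic}
We return to $d\geq2$ and fix $\ell<\ell_c$. In this section we prove Theorem~\ref{t:clt}, except for the positivity of $\sigma$.

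\subsection{Integral representations}
Let $T_x^r(u)$ be the largest level $a$ such that a connected subset of $\{u\geq a\}\cap(x+\Lambda_r)$ contains $x$ and meets $x+\partial\Lambda_r$. Put $T_x^\infty=\inf_rT_x^r$, so that $x\in\{u\geq\ell\}_\infty$ if and only if $T_x^\infty(u)\geq\ell$. These functionals are increasing in $u$ and commute with the addition of constants. Hence they are $1$-Lipschitz in the supremum norm. By Theorem~\ref{t:decay}, for any unit face $F$,
\begin{equation}\label{e:local}
\P\big(T_x^r(f)\geq\ell>T_x^\infty(f)\text{ for some }x\in F\big)\leq Ce^{-cr}.
\end{equation}

Write $J_xu=(\nabla u(x),\nabla^2u(x))\in\R^{d_*}$, where $d_*=d+d(d+1)/2$. A \emph{weight} is a measurable function $w:\R^{d_*}\to\R$ with
\[
\|w\|:=\int|w(j)|(1+|j|)^{-N}\,dj<\infty,\qquad N=d_*+d+1.
\]
For a unit face $F$ and $r\in[1,\infty]$ put
\[
X_F^{w,r}=\int_Fw(J_xf)\,\ind\{T_x^r(f)\geq\ell\}\,dx,
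\]
where $dx$ is Hausdorff measure of dimension $\dim F$.

\begin{lemma}\label{l:rep}
For each $\star$, almost surely
\begin{equation}\label{e:rep}
\mu_\star(\Lambda_n)=\sum_{B_v\subseteq\Lambda_n}X_v+\sum_{F\subseteq\partial\Lambda_n}X_{F,n},
\end{equation}
where the second sum is over unit faces. The term attached to a face $F$ (with $F=B_v$ in the first sum) is the $L^2$ limit of both $X_F^{w_m,m}$ and $X_F^{w_m,\infty}$ as $m\to\infty$, for weights $w_m$ satisfying
\begin{equation}\label{e:adm}
\|w_m\|\leq C\qquad\text{and}\qquad\E\Big[\Big(\int_F|w_m(J_xf)|\,dx\Big)^{5/2}\Big]\leq C.
\end{equation}
The weights for $X_v$ are bounded, Lipschitz and independent of $v$.
\end{lemma}
\begin{proof}
Almost surely $F$ meets finitely many excursion components, so $X_F^{w_m,m}=X_F^{w_m,\infty}$ for large $m$. Given \eqref{e:adm}, it therefore suffices to check almost sure convergence of $X_F^{w_m,\infty}$.

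\underline{Volume:} Take $w_m=1$ and no boundary terms.

\underline{Surface area:} The vector field $\mathbf n=\nabla f/|\nabla f|$ is bounded and has finitely many singular points in $\Lambda_n$. It is the inward normal on $\partial\{f\geq\ell\}_\infty$. By the divergence theorem,
\[
\mu_\SA(\Lambda_n)=-\int_{\Lambda_n\cap\{f\geq\ell\}_\infty}\operatorname{div}\mathbf n+\int_{\partial\Lambda_n\cap\{f\geq\ell\}_\infty}\mathbf n\cdot\mathbf e,
\]
where $\mathbf e$ is the outward normal of $\Lambda_n$. The boundary weights are bounded. In the interior $-\operatorname{div}\mathbf n=w_\SA(J_xf)$, where $w_\SA(j_1,j_2)$ is linear in $j_2$ and bounded by $C|j_2|/|j_1|$. So $\|w_\SA\|<\infty$. Let $w_m$ be $w_\SA$ multiplied by smooth cut-offs increasing to one on $\{j_1\neq0\}$.

As $\|f\|_{C^2(B_0)}$ has all moments, \eqref{e:adm} follows if $\int_{B_0}|\nabla f|^{-1}\in L^p$ for every $p<3$. Non-degeneracy gives $\Var[\partial_1f(y)\mid\nabla f(x)]\geq c|x-y|^2$ for $x,y\in B_0$. Thus $V(t)=\Vol[B_0\cap\{|\nabla f|\leq t\}]$ satisfies, for $t\leq1$ and $p\geq2$,
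\[
\E[V(t)^p]\leq\E[V(t)^2]\leq C\iint_{B_0^2}t^d\,\frac{t}{|x-y|}\,dx\,dy\leq Ct^3.
\]
Since $\int_{B_0}|\nabla f|^{-1}\leq1+\int_0^1V(t)t^{-2}\,dt$, Minkowski's inequality gives the claim.

\underline{Euler characteristic:} By Morse's theorem \cite[Section~9.4]{at},
\[
\mu_\EC(\Lambda_n)=\sum_E\sum_x\operatorname{sgn}\det(-\nabla_E^2f(x)).
\]
Here $E$ runs over the open faces of $\Lambda_n$, and $x$ runs over the critical points of $f|_E$ in $\{f\geq\ell\}_\infty$ at which the derivatives of $f$ in the outward coordinate directions normal to $E$ are positive. Split each $E$ into unit faces $F$ of the same dimension. Almost surely no critical point lies on the relative boundary of such a face.

Let $\delta_m$ be a smooth approximate identity supported in the ball of radius $1/m$. Take the weight $\delta_m(\nabla_Ff)\det(-\nabla_F^2f)$, multiplied by the indicator of the sign conditions. When $F=B_v$ there are no sign conditions, and we multiply instead by a smooth cut-off which equals one when $|\nabla^2f|\leq m$. The critical points are non-degenerate and not at level $\ell$, so a change of variables gives almost sure convergence.

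Clearly $\|w_m\|\leq C$. By the area formula, $\int_F|w_m(J_xf)|\,dx\leq\int\delta_m(y)N_F(y)\,dy$, where $N_F(y)$ counts the solutions of $\nabla_Ff=y$ in $F$. Since $f$ is $C^4$ and non-degenerate, the third moments of $N_F(y)$ are bounded uniformly over $|y|\leq1$, by \cite{gs} in the form stated in \cite[Proposition~4.14]{mca}. This gives \eqref{e:adm}.
\end{proof}

\subsection{A covariance estimate}
For every $n\geq3$ there is $\chi_n\in\cS$ with $\chi_n\geq0$ and $\chi_n(z)=1+O(|z|^n)$ as $z\to0$. Indeed, take a dilate of $(1-(1-\varphi)^n)^2$, where $\varphi\in\cS$ and $\varphi(0)=1$. If $t\geq1$, the product of $\chi_n(\cdot/t)$ with any polynomial lies in $\cS$.

\begin{proposition}\label{p:cov}
There is $C_d$, depending only on $d$, such that for each $\delta\in(0,1/4)$ the following holds with some $C_\delta$. If $R=|x-y|\geq C_\delta$, $1\leq r,r'\leq R^\delta$ and $a,a'\in\R$, then for all weights $w,w'$
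\[
\big|\Cov\big[w(J_xf)\ind\{T_x^r(f)\geq a\},\,w'(J_yf)\ind\{T_y^{r'}(f)\geq a'\}\big]\big|\leq C_\delta\|w\|\|w'\|R^{-\beta+C_d\delta}.
\]
\end{proposition}
\begin{proof}
Constants may depend on $\delta$, except in exponents. Denote the two random variables by $\Xi(f)$ and $\Xi'(f)$.

\emph{Step 1: splitting off polynomials.} Let $t=R^{2\delta}$ and fix $n\geq3$ with $\delta(n-2)\geq\beta$. For a polynomial $P$ of degree at most two, put $|P|=|P(0)|+|J_0P|$ and
\[
E_xP(z)=P(z-x)\,\chi_n\Big(\frac{z-x}t\Big)\Big(1-\Big(\frac{(z-x)\cdot(y-x)}{R^2}\Big)^n\Big)^3.
\]
Define $E_yP$ by exchanging $x$ and $y$. Then $E_xP\in\cS$, $\|E_xP\|_2\leq C|P|t^{2+d/2}$, $J_x(E_xP)=J_0P$ and $J_y(E_xP)=0$. Moreover,
\begin{equation}\label{e:approx}
|E_xP-P(\cdot-x)|\leq C|P|R^{-\beta}\ \text{ on }x+\Lambda_{R^\delta},\qquad|E_xP|\leq C|P|R^{-\beta}\ \text{ on }y+\Lambda_{R^\delta}.
\end{equation}

Let $e_i$ run over the functions $\lambda E_xP$ and $\lambda E_yP$, with $P$ in the basis dual to the coordinates $(P(0),J_0P)$. We choose $\lambda=ct^{-2-d/2}$ so that $\sum_i\|k_{e_i}\|_2^2\leq1$. By adding an independent Gaussian vector to $(W(k_{e_i}))_i$, we obtain a standard Gaussian vector $\xi$ with $\Cov[f(z),\xi_i]=e_i(z)$. Then $u=f-\sum_i\xi_ie_i$ is independent of $\xi$. In other words,
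\[
f=u+\lambda E_xP+\lambda E_yP',
\]
where $u,P,P'$ are independent, and $P,P'$ have independent standard Gaussian coordinates.

The covariance of $u$ is $K-\sum_ie_i\otimes e_i$. By \eqref{e:approx}, all covariances between $(u|_{x+\Lambda_r},J_xu)$ and $(u|_{y+\Lambda_{r'}},J_yu)$ are $O(R^{-\beta})$.

\emph{Step 2: removing the errors.} Let $\tilde\Xi=\Xi(u+\lambda P(\cdot-x))$ and $\tilde\Xi'=\Xi'(u+\lambda P'(\cdot-y))$. The arguments of the weights are unchanged by this substitution, and they do not involve $P(0)$ or $P'(0)$. By \eqref{e:approx}, the thresholds change by at most $C\lambda R^{-\beta}(|P|+|P'|)$. The new thresholds equal $\lambda P(0)$ and $\lambda P'(0)$ plus functions of $(u,J_0P,J_0P')$. So, given $(u,J_0P,J_0P')$, one of the two indicators changes with probability at most $CR^{-\beta}(1+|J_0P|+|J_0P'|)$.

Let $\gamma_\lambda$ be the density of $\lambda J_0P$. For all $j,j'\in\R^{d_*}$,
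\begin{equation}\label{e:gamma}
\big(1+|j-j'|/\lambda\big)\gamma_\lambda(j-j')+|\nabla\gamma_\lambda(j-j')|\leq C\lambda^{-d_*-1}(1+|j'|)^N(1+|j|)^{-N}.
\end{equation}
Integrating over $J_0P$ and $J_0P'$ with $j'=J_xu$ and $j'=J_yu$, and then over $u$, we obtain
\[
\big|\Cov[\Xi(f),\Xi'(f)]-\Cov[\tilde\Xi,\tilde\Xi']\big|\leq C\lambda^{-2d_*-2}\|w\|\|w'\|R^{-\beta}.
\]

\emph{Step 3: averaging.} Given $u$, the variables $\tilde\Xi$ and $\tilde\Xi'$ are independent. Their covariance is therefore that of their conditional means $F(u)$ and $F'(u)$. Let $Q_j$ be the polynomial of degree at most two with $Q_j(x)=0$ and $J_xQ_j=j$. Then
\[
F(u)=\int w(j)\,\gamma_\lambda(j-J_xu)\,\Phi\Big(\frac{T_x^r(u+Q_{j-J_xu})-a}\lambda\Big)\,dj.
\]
Regard $F$ as a function of the pair $(u|_{x+\Lambda_r},J_xu)$. By \eqref{e:gamma} it satisfies the hypothesis of Lemma~\ref{l:lip} with constant $Cr^2\lambda^{-d_*-2}\|w\|$. The same applies to $F'$. Since $u=\E[f\mid u]$, the $L^{2N}$ norms of the suprema in that lemma are at most $CR^{d\delta}$. The result follows from Lemma~\ref{l:lip} and Step 1.
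\end{proof}

\subsection{The central limit theorem}
Put $\beta'=(\beta+d)/2>d$. Let $F,F'$ be unit faces at distance $R$, let $w,w'$ be weights satisfying \eqref{e:adm} on them, and let $r,r'\in[1,\infty]$. We claim that
\begin{equation}\label{e:sum}
|\Cov[X_F^{w,r},X_{F'}^{w',r'}]|\leq C(1+R)^{-\beta'}.
\end{equation}
For bounded $R$ this follows from \eqref{e:adm}. For large $R$, fix $\delta$ with $C_d\delta<\beta-\beta'$, and replace $r,r'$ by their minima with $R^\delta$. By \eqref{e:local}, \eqref{e:adm} and H\"older's inequality, this changes each variable by $O(e^{-cR^\delta})$ in $L^2$. Now integrate Proposition~\ref{p:cov} over $F\times F'$.

By Lemma~\ref{l:rep}, the bound \eqref{e:sum} also holds for the terms of \eqref{e:rep}. So the boundary sum has variance $O(n^{d-1})$, and
\[
(2n)^{-d}\Var[\mu_\star(\Lambda_n)]\to\sigma^2:=\sum_{v\in\Z^d}\Cov[X_0,X_v]\in[0,\infty).
\]

It remains to prove the CLT for the stationary field $(X_v)$. We use the following principle. Let $X^m$ be jointly stationary fields such that $X_0^m\to X_0$ in $L^2$ and $\sum_v\sup_{m,m'}|\Cov[X_0^m,X_v^{m'}]|<\infty$. By dominated convergence,
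\[
\sup_n\,(2n)^{-d}\Var\Big[\sum_{B_v\subseteq\Lambda_n}(X_v-X_v^m)\Big]\leq\sum_v|\Cov[X_0-X_0^m,X_v-X_v^m]|\to0.
\]
So if every $X^m$ satisfies the CLT, with variance equal to the sum of its covariances, then so does $X$. We apply this three times.
\begin{enumerate}
\item By Lemma~\ref{l:rep} and \eqref{e:sum}, we may replace $X_v$ by $X_{B_v}^{w_m,m}$ for a fixed $m$.
\item We may then replace $\ind\{T_x^m\geq\ell\}$ by $\epsilon^{-1}\int_{\ell-\epsilon}^\ell\ind\{T_x^m\geq a\}\,da$ for a fixed $\epsilon>0$. The variables are bounded and converge almost surely as $\epsilon\to0$. Their covariances are dominated by Proposition~\ref{p:cov}.
\item The new variables are bounded Lipschitz functions of $f$ and its derivatives of order at most two on $v+\Lambda_{m+1}$. We may finally replace $f$ by $f_L$ for a fixed $L$. Convergence as $L\to\infty$ follows from Lemma~\ref{l:trunc}. Domination follows from Lemma~\ref{l:lip}, because $|\Cov[\partial^\alpha f_L(x),\partial^{\alpha'}f_{L'}(y)]|\leq C(1+|x-y|)^{-\beta}$ uniformly in $L,L'\geq1$ and $|\alpha|,|\alpha'|\leq2$.
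\end{enumerate}
We are left with a bounded, stationary, finitely dependent field, for which the CLT is classical (see \cite{bol}).

\section{Positivity of the limiting variance}
Write $X_v(u)$ for the interior term of \eqref{e:rep} evaluated at a function $u$. For $h\in\cS$ put
\[
D_v(h)=\E[X_v(f+h)]-\E[X_v(f)].
\]
By \eqref{e:cm} and Lemma~\ref{l:rep}, $\E[X_v(f+h)]$ is the limit of $\E[X_{B_v}^{w_m,\infty}(f+h)]$. Since $J_xf$ has a Gaussian density and $\|w_m\|\leq C$, it follows that
\begin{equation}\label{e:bounded}
|D_v(h)|\leq C(1+\|h\|_{C^2(B_v)})^N.
\end{equation}

\begin{lemma}\label{l:zero}
If $\sigma=0$, $h\in\cS$ and $\sum_v|D_v(h)|<\infty$, then $\sum_vD_v(h)=0$.
\end{lemma}
\begin{proof}
Let $k=k_h$, and put $\Theta_z=\exp(W(k(\cdot-z))-\frac12\|k\|_2^2)$ for $z\in\Z^d$. By \eqref{e:cm}, $\Cov[X_v,\Theta_z]=D_{v-z}(h)$. Summing over the unit cubes in $\Lambda_n$, we get
\[
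(2n)^{-d}\Cov\Big[\sum_vX_v,\sum_z\Theta_z\Big]\to\sum_vD_v(h).
\]
Also $\Cov[\Theta_0,\Theta_z]=e^{c_z}-1\leq c_z+C_hc_z^2$, where the numbers $c_z=\langle k,k(\cdot-z)\rangle$ are the Fourier coefficients of the bounded function $|\hat k|^2$ on $[-\pi,\pi]^d$. Hence $\Var[\sum_z\Theta_z]=O(n^d)$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{l:far}
Let $h\in\cS$ be non-negative, let $r\geq1$, and put $\epsilon=\|h\|_{C^2(v+\Lambda_{r+1})}$. If $\epsilon r^{4+d/2}\leq c$, then $|D_v(h)|\leq C(\epsilon r^{4+d/2}+e^{-cr})$.
\end{lemma}
\begin{proof}
Fix $x\in B_v$, and let $w$ be the positive or negative part of $w_m$. Write $\Xi_r(u)=w(J_xu)\ind\{T_x^r(u)\geq\ell\}$. Let $P$ be the polynomial of degree at most two with $P(0)=0$ and $J_0P=J_xh$. For a large constant $C_1$, put
\[
e^\pm(z)=\big(P(z-x)\pm C_1\epsilon(1+|z-x|^4)\big)\,\chi_3\Big(\frac{z-x}{C_1r}\Big).
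\]
Then $e^\pm\in\cS$, $J_xe^\pm=J_xh$ and $\|e^\pm\|_2\leq C\epsilon r^{4+d/2}$. Also $e^-\leq0\leq h$ everywhere, and $e^+\geq h$ on $x+\Lambda_r$. Hence
\[
\Xi_\infty(f+e^-)\leq\Xi_\infty(f+h)\leq\Xi_r(f+e^+).
\]
Let $k=k_{e^\pm}$. Given $J_xf=j$, the variable $W(k)$ is Gaussian with mean $O(\|k\|_2|j|)$ and variance at most $\|k\|_2^2$. So by \eqref{e:cm}, removing $e^\pm$ changes the expectations of the outer terms by at most $C\|w\|\|k\|_2$. Finally, $\int_{B_v}\E[\Xi_r(f)-\Xi_\infty(f)]\,dx\leq Ce^{-cr}$ by \eqref{e:local} and \eqref{e:adm}. Integrate over $x$ and let $m\to\infty$.
\end{proof}

Let $p\geq4\pi/\omega$ be a multiple of four, and let $D=[-p/4,3p/4]^d$. We use the two \emph{patterns}
\[
H\equiv1\qquad\text{and}\qquad H_p(x)=\sum_{i=1}^d\big(1-\cos(2\pi x_i/p)\big).
\]
Say that a pattern $H$ has \emph{density} $\vartheta$ if
\[
p^{-d}\sum_{B_v\subseteq D}\E[X_v(f+h_i)]\to\vartheta
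\]
whenever $\lambda_i\to\infty$ and $h_i\in\cS$ are non-negative with $h_i-\lambda_iH\to0$ in $C^2_{\mathrm{loc}}$.

\begin{lemma}\label{l:density}
If $\sigma=0$ and a pattern $H$ has density $\vartheta$, then $\vartheta=\E[X_0]$.
\end{lemma}
\begin{proof}
Let $\epsilon>0$. There is $\lambda\geq1$ such that the average over $D$ above is within $\epsilon$ of $\vartheta$ for every non-negative $h\in\cS$ with $\|h-\lambda H\|_{C^2(\Lambda_\lambda)}\leq1/\lambda$. Otherwise we could build a sequence contradicting the definition of density.

Take $\varphi\geq0$ in $\cS$ with $\int\varphi=1$ and spectrum in $[-\omega/2,\omega/2]^d$. Put $h=\lambda H\cdot(\varphi\ast\ind_{\Lambda_m})\in\cS$. Its $C^2$ norm is bounded uniformly in $m$. Together with their derivatives, $h$ outside $\Lambda_m$ and $h-\lambda H$ inside $\Lambda_m$ decay faster than any power of the distance to $\partial\Lambda_m$, again uniformly in $m$.

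By \eqref{e:bounded}, and by Lemma~\ref{l:far} with $r=\dist(v,\Lambda_m)/(2d)$, the sum of $|D_v(h)|$ over cubes outside $\Lambda_m$ is $O(m^{d-1})$. All but $O(m^{d-1})$ of the cubes inside $\Lambda_m$ lie in translates of $D$ by $p\Z^d$ to which our choice of $\lambda$ applies. Hence
\[
\Big|(2m)^{-d}\sum_vD_v(h)-(\vartheta-\E[X_0])\Big|\leq\epsilon+O(1/m).
\]
The sum vanishes by Lemma~\ref{l:zero}. Let $m\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t:clt}]
By Lemma~\ref{l:density}, it suffices to find a pattern whose density differs from $\E[X_0]$. Let $h_i$ be as in the definition of density. The set $\{H>0\}$ is open, connected and dense, so it meets $\{f\geq\ell\}_\infty$. Since $h_i\geq0$, it follows that almost surely
\begin{equation}\label{e:absorb}
\text{each compact subset of $\{H>0\}$ lies in $\{f+h_i\geq\ell\}_\infty$ for all large $i$.}
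\end{equation}

\underline{Volume:} By \eqref{e:absorb}, $H\equiv1$ has density one, whereas $\E[X_0]\leq1-\Phi(\ell)<1$.

\underline{Surface area:} Take $H\equiv1$. Then $J_xh_i\to0$ uniformly on $D$. By continuity of translations in $L^1$, we have $w_\SA(J_x(f+h_i))\to w_\SA(J_xf)$ in $L^1(\P\otimes dx)$. With \eqref{e:absorb}, this shows that the density is $\E[w_\SA(J_0f)]$. This vanishes, because $w_\SA$ is linear in $\nabla^2f(0)$, which is centred and independent of $\nabla f(0)$. On the other hand, \eqref{e:rep} gives $\E[X_0]=\lim_n(2n)^{-d}\E[\mu_\SA(\Lambda_n)]$, which is positive by \cite[Theorem~1.3]{mca}.

\underline{Euler characteristic:} Take $H=H_p$. Its critical points in $D$ are the $2^d$ points of $\{0,p/2\}^d$. They are non-degenerate, and their signs $\operatorname{sgn}\det(-\nabla^2H_p)$ sum to zero. Almost surely $(f+h_i)/\lambda_i\to H_p$ in $C^2(D)$. So for large $i$ the function $f+h_i$ has exactly $2^d$ critical points in $D$, which converge to those of $H_p$ and have the same signs.

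By \eqref{e:absorb}, all of them eventually lie in the unbounded component, except possibly the local minimum $x_i\to0$, whose sign is $(-1)^d$. For large $i$,
\[
f(x_i)\leq(f+h_i)(x_i)\leq f(0)+h_i(0),
\]
so $(f+h_i)(x_i)\to f(0)$. If $f(0)<\ell$, then $x_i$ is eventually outside the excursion set. If $f(0)>\ell$, then a small ball around $0$ lies in $\{f\geq\ell\}$, and by \eqref{e:absorb} $x_i$ is eventually in the unbounded component. Thus, almost surely,
\begin{equation}\label{e:eclimit}
\sum_{B_v\subseteq D}X_v(f+h_i)\to(-1)^{d+1}\ind\{f(0)<\ell\}.
\end{equation}

The left side is bounded in modulus by the number $N_i$ of critical points of $f+h_i$ in $D$. Let $\pi_1$ be the density of $\nabla f(0)$. By the Kac--Rice formula,
\[
\E[N_i]=\int_D\E\big|\det\big(\nabla^2f(x)+\nabla^2h_i(x)\big)\big|\,\pi_1(\nabla h_i(x))\,dx.
\]
Away from the critical points of $H_p$ the integrand tends to zero uniformly. Near each of them, the substitution $y=\nabla h_i(x)$ shows that the contribution tends to one. So $\E[N_i]\to2^d$, and $N_i\to2^d$ in $L^1$ by Scheff\'e's lemma. We may therefore take expectations in \eqref{e:eclimit}, and $H_p$ has density $(-1)^{d+1}\Phi(\ell)p^{-d}$. This depends on $p$, so it differs from $\E[X_0]$ for some choice of $p$.
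\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
Let $k=\ind_{\Lambda_{2n}}$ and $h=q\ast k\geq0$. On $\Lambda_n$ we have $h\geq\int_{\Lambda_n}q\geq c\log n$. Replacing $f$ by $f+\epsilon h$ enlarges the union of the unbounded components by at least a layer of width $(1+o(1))\epsilon h/|\nabla f|$ along its boundary. By the Cameron--Martin formula and Fatou's lemma,
\begin{align*}
\Cov[\mu_\Vol(\Lambda_n),W(k)]&=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\E\big[\Vol[\Lambda_n\cap\{f+\epsilon h\geq\ell\}_\infty]\big]\\
&\geq\E\int_{\Lambda_n\cap\partial\{f\geq\ell\}_\infty}\frac{h}{|\nabla f|}\,d\mathcal H^{d-1}\geq cn^d\log n.
\end{align*}
The last step uses stationarity and the fact that $\partial\{f\geq\ell\}_\infty$ is a non-empty hypersurface. Since $\Var[W(k)]=(4n)^d$, the Cauchy--Schwarz inequality gives $\Var[\mu_\Vol(\Lambda_n)]\geq cn^d\log^2n$.
\end{proof}

\end{document}
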